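\documentclass[11pt, letterpaper]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defi}[thm]{Definition}
\newtheorem{case}{Case}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\operatorname{ind}}

\title{Long cycles are fractalizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every sufficiently large $k$ and every $n$, the $n$-vertex graphs with the most induced copies of the cycle $C_k$ are exactly the iterated balanced blow-ups of $C_k$. In particular, the inducibility of $C_k$ is $k!/(k^k-k)$. This confirms a 1975 conjecture of Pippenger and Golumbic for all but finitely many $k$.

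Lidick\'y, Mattes, and Pfender solved the problem for $k=5$ and all $n$. For long cycles, the best upper bound, due to Kr\'al', Norin, and Volec, exceeded the conjectured value by a factor of about two. Our proof compares a uniformly random induced cycle with a greedy random walk, and it needs no computer.

\noindent\textit{Keywords: inducibility, cycles, fractalizer, entropy}\\
\textit{Mathematics Subject Classification: 05C35, 05C38}
\end{abstract}

\section{Introduction}

Let $H$ be a graph on $k$ vertices, and let $I_H(n)$ be the largest number of $k$-sets inducing $H$ in a graph on $n$ vertices. Graphs attaining this number are \emph{extremal}. The \emph{inducibility} of $H$ is
\[
\ind(H):=\lim_{n\to\infty}I_H(n)\Big/\binom nk .
\]
A \emph{blow-up of $H$} has one non-empty part for each vertex of $H$. Two parts are completely joined if the corresponding vertices are adjacent, and have no edges between them otherwise. The graphs inside the parts are arbitrary. The blow-up is \emph{balanced} if the part sizes differ by at most one. An \emph{iterated balanced blow-up of $H$} is either a graph on fewer than $k$ vertices, or a balanced blow-up of $H$ whose parts induce iterated balanced blow-ups of $H$.

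This construction gives $\ind(H)\ge k!/(k^k-k)$, and Pippenger and Golumbic~\cite{PG} conjectured equality for all cycles $C_k$ with $k\ge5$. Two cases have been settled, both by flag algebras: $k=5$ by Balogh, Hu, Lidick\'y, and Pfender~\cite{BHLP}, and $k=6$ by Brandt, Lidick\'y, and Pfender, see~\cite{Brandt}. For general $k$, the argument of~\cite{PG} gives $\ind(C_k)\le(2e+o(1))k!/k^k$. Hefetz and Tyomkyn~\cite{HT} lowered the constant to $128e/81$, and Pfender and Phillips lowered it to $e$, see~\cite{KNV}. The best bound so far is $I_{C_k}(n)\le 2n^k/k^k$, by Kr\'al', Norin, and Volec~\cite{KNV}.

One can ask for much more than the limit. The following notion is due to Fox, Huang, and Lee~\cite{FHL}.

\begin{defi}
We call $H$ a \emph{fractalizer} if every extremal graph for $H$, of any order, is an iterated balanced blow-up of $H$.
\end{defi}

Almost all graphs are fractalizers~\cite{FHL}; see Yuster~\cite{Yuster} for a related result, and Fox, Sauermann, and Wei~\cite{FSW} for random Cayley graphs. Kiem and Wei~\cite{KW} recently gave the first explicit non-trivial examples, among them all large Paley graphs of prime order. Their criterion, like that of~\cite{FSW}, needs any two vertices of $H$ to be distinguished by many other vertices, which is far from true in a cycle. Lidick\'y, Mattes, and Pfender~\cite{LMP} proved that every extremal graph for $C_5$ on $n\ge 5$ vertices is a balanced blow-up, except for the M\"obius ladder and its complement at $n=8$. We prove the same for all long cycles, with no exceptional graph.

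\begin{thm}\label{main}
There is a $k_0$ such that for all $k\ge k_0$ and all $n\ge k$, every $n$-vertex graph with the maximum number of induced copies of $C_k$ is a balanced blow-up of $C_k$. Consequently, for $k\ge k_0$, the cycle $C_k$ is a fractalizer and
\[
\ind(C_k)=\frac{k!}{k^k-k}.
\]
\end{thm}

The threshold does not depend on $n$. We do not obtain an explicit value for it, and the conjecture of Pippenger and Golumbic remains open for $7\le k<k_0$. For the fractalizer property some threshold is necessary. It is reported in~\cite{LMP} that $C_7$ and $C_8$ are not fractalizers, and conjectured there that $C_9$ is one. The next example shows that the property does not hold for all $k\ge9$.

\begin{prop}\label{eleven}
$C_{11}$ is not a fractalizer.
\end{prop}

\begin{proof}
Take the M\"obius ladder on $16$ vertices, which has $8$ rungs. There are $16$ ways to choose three pairwise non-consecutive rungs. Each choice gives two induced $11$-cycles, which go around the ladder once and change rails at the chosen rungs. So the ladder has at least $32$ induced $11$-cycles, and a balanced blow-up of $C_{11}$ on $16$ vertices has exactly $2^5=32$. The ladder is not such a blow-up, since any two of its vertices are distinguished by a third.
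\end{proof}

Our starting point is the greedy construction of induced paths from~\cite{PG}, read as a random process as in~\cite{KNV}. We measure its distance from a uniformly random induced cycle by relative entropy. (Entropy was applied to the edge version of the problem in~\cite{CCLY,WZL}.) In an extremal graph, the total distance over all steps is bounded. The main new step is to deduce from this that almost every vertex can replace a vertex of a typical cycle. This removes the factor two. A martingale argument then produces a partition that carries almost all cycles. The remaining defects are removed, and the parts are balanced, by stability arguments of the kind used in~\cite{BHLP,FHL,LMP}.

\section{Proof of Theorem~\ref{main}}

A \emph{module} of a graph is a vertex set $S$ such that every other vertex is adjacent to all or none of $S$. A graph is \emph{prime} if it has no proper module with at least two vertices. An induced prime subgraph of a blow-up lies inside one part or has at most one vertex in each part. Paths on at least four vertices and cycles on at least five vertices are prime. So is a long cycle with one chord. Indeed, a non-trivial module there would have at most three vertices and at least two outside neighbors, so any two of its vertices would be opposite on a $4$-cycle. But there is at most one $4$-cycle, and its opposite vertices have different degrees.

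Write $I(n)=I_{C_k}(n)$. Since $C_k$ is prime, the parts of an extremal blow-up are themselves extremal. So the first statement of the theorem implies by induction that $C_k$ is a fractalizer. It also gives $I(n)=(n^k-n)/(k^k-k)$ when $n$ is a power of $k$, which determines $\ind(C_k)$.

Suppose that the first statement fails. Then there is a sequence of extremal graphs $G=(V,E)$, with $k\to\infty$ and $n=|V|\ge k$, none of which is a balanced blow-up. Let $q=\lfloor n/k\rfloor$. Passing to a subsequence, we assume that $q$ is constant or $q\to\infty$. All asymptotic notation refers to this sequence, and \emph{whp} means with probability $1-o(1)$. Note that for constant $q$, a set of size $o(q)$ is eventually empty.

From now on, a \emph{cycle} is an induced $k$-cycle of $G$, and a \emph{labelled cycle} is one of its $2k$ orderings $(x_1,\dots,x_k)$, with indices modulo $k$. For $S\subseteq V$, let $D(S)$ be the number of cycles containing $S$, and let $N(S)$ be the set of vertices with a neighbor in $S$. The set $N(S)$ may meet $S$. Let $\Delta$ be the maximum degree of $G$. Put
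\[
\lambda=\log(1+1/q),\qquad \beta=qe^{-\lambda q},\qquad \phi(t)=\beta e^{\lambda t},\qquad \Pi=\beta^ke^{\lambda n}.
\]
Then $1/(2q)\le\lambda\le1/q$ and $q/e\le\beta\le q$. The number $\Pi$ is the product of the part sizes of a balanced blow-up, so $I(n)\ge\Pi\ge q^k$. The function $\phi$ is strictly convex with $\phi(q)=q$ and $\phi(q+1)=q+1$. Hence $t\le\phi(t)$ for all integers $t$. Moreover, for integers $t$,
\begin{equation}\label{tight}
\phi(t)\le(1+o(1))t\quad\text{implies}\quad q-o(q)\le t\le q+1+o(q).
\end{equation}
For $q\to\infty$, this follows from $\phi(xq)/q=e^{\lambda q(x-1)}$ and $\lambda q\to1$.

\begin{lem}\label{count}
Let $\emptyset\ne S\subseteq V$ and $w(S)=\beta^{-|S|}e^{-\lambda|N(S)|}$.
\begin{enumerate}
\item Every vertex $v$ satisfies $D(v)\ge\Pi/(q+2)$.
\item $\Delta=O(q)$.
\item If $G[S]$ has $O(1)$ components, then $D(S)=O(\Pi\, w(S))$. In particular, $D(S)=O(\Pi/q^{|S|})$ for $|S|\le4$.
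\end{enumerate}
\end{lem}

\begin{proof}
We use Zykov symmetrization. Replacing $v$ by a copy of $u$ does not increase the number of cycles, so $D(v)\ge D(u)-D(\{u,v\})$. Summing over $u\neq v$ gives $(n+k-1)D(v)\ge kI(n)$, which implies the first statement.

Suppose that $G[S]$ has no isolated vertex, and let $S^\circ$ be its set of vertices of degree two. We show by downward induction on $|S|\le k$ that
\begin{equation}\label{basic}
D(S)\le\beta^{k-|S|}e^{\lambda(n-|N(S^\circ)|)}.
\end{equation}
This is clear if $|S|=k$ or $D(S)=0$. Otherwise, take a vertex $y$ of degree one in $G[S]$. On any cycle containing $S$, its second neighbor $z$ is one of the $t$ vertices of $N(y)\setminus N(S^\circ)$. Adding $z$ to $S$ enlarges $N(S^\circ)$ by at least these $t$ vertices, and $t\le\beta e^{\lambda t}$. This proves \eqref{basic}.

If $v$ has degree $d$, then \eqref{basic}, applied to the paths with middle vertex $v$, gives $D(v)\le\Pi d^2e^{-\lambda d}/\beta^3$. Together with the first statement, this forces $d=O(q)$.

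For the third statement, first add to $S$ a neighbor on the cycle of each isolated vertex. Each addition has at most $\Delta$ options and divides $w(S)$ by at least $\beta$. Then apply \eqref{basic}, noting that $|N(S)|\le|N(S^\circ)|+O(\Delta)$.
\end{proof}

We next define the greedy walk. For a sequence of vertices $\rho=(x_1,\dots,x_\ell)$, let
\[
N^-(\rho)=N(\{x_1,\dots,x_{\ell-1}\})\qquad\text{and}\qquad F(\rho)=N(x_\ell)\setminus N^-(\rho).
\]
The vertices of $F(\rho)$ are the \emph{candidates}. A sequence $y=(y_1,\dots,y_s)$ is an \emph{extension of $\rho$ of length $s$} if $y_{i+1}\in F(\rho y_1\dots y_i)$ for $0\le i<s$. The \emph{walk from $\rho$} appends each candidate with probability $1/\phi(|F(\rho)|)$ and continues from the longer sequence. With the remaining probability it stops. It begins with a given extension $y$ of length $s$ with probability
\begin{equation}\label{prob}
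p_\rho(y)=\beta^{-s}\exp\bigl(-\lambda|N^-(\rho y)\setminus N^-(\rho)|\bigr).
\end{equation}
We will use three consequences of the definition.
\begin{itemize}
\item[(W1)] A vertex is a candidate at most once. So it is chosen at most once, and with probability at most $1/\beta$.
\item[(W2)] There are at most $\beta^se^{\lambda(n-|N^-(\rho)|)}$ extensions of $\rho$ of length $s$.
\item[(W3)] For fixed $s$, every extension $y$ of length $s$ has $p_\rho(y)=\Theta(q^{-s})$.
\end{itemize}

Let $X=(X_1,\dots,X_k)$ be a uniformly random labelled cycle. Its distribution is invariant under rotation of the indices. The \emph{twin class} $T_i$ is the set of vertices whose neighbors on $X-X_i$ are exactly $X_{i-1}$ and $X_{i+1}$. The twin classes are disjoint and have size at most $\Delta$. Also $X_i\in T_i$, and any vertex of $T_i$ can replace $X_i$. The following lemma is the heart of the argument. It is proved in Section~\ref{sec:key}.

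\begin{lem}\label{key}
Whp $q-o(q)\le|T_1|\le q+1+o(q)$. Further, the expected number of vertices outside $T_1\cup\dots\cup T_k$ is $o(n)$.
\end{lem}

Given disjoint sets $V_1,\dots,V_k$, consider a pair of vertices from two different sets $V_i$ and $V_j$. Borrowing a term from~\cite{BHLP,LMP}, we call the pair \emph{funky} if it is an edge and $j\ne i\pm1$, or a non-edge and $j=i\pm1$. Lemma~\ref{key} gives sets with $o(kq^2)$ funky pairs. This is too weak for a direct cleaning argument, so we first prove the following stronger statement.

\begin{lem}\label{partition}
There are disjoint sets $A_1,\dots,A_k$ such that $A_1\times\dots\times A_k$ contains at least $(1-o(1))\Pi$ labelled cycles.
\end{lem}

\begin{proof}
In this proof only, every edge with an end outside $V_1\cup\dots\cup V_k$ is also counted as funky.

\begin{claim}\label{rough}
There are disjoint sets $V_1,\dots,V_k$ of size at most $\Delta$ that cover all but $o(n)$ vertices and give $o(kq^2)$ funky pairs, and such that $q/2\le|V_i|\le3q$ for all but $o(k)$ indices $i$.
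\end{claim}

\begin{proof}
We take the twin classes of a suitable outcome of $X$. By Lemma~\ref{key} and Markov's inequality, it suffices to show that the expected number of funky pairs $uv$ with $u\in T_i$ and $v\in T_j$ is $o(kq^2)$. Given such a pair, let $X'$ arise from $X$ by replacing $X_i$ with $u$. Then $v$ has between one and four neighbors on $X'$, and it lies in no twin class of $X'$. Given $X'$ and $v$, the index $i$ is within distance two of the index of one of these neighbors, and there are at most $\Delta$ options for $X_i$. So the expectation is $O(\Delta)\cdot o(n)=o(kq^2)$.
\end{proof}

Fix these sets, and let $\gamma\to0$ slowly. Call $V_i$ \emph{fine} if $q/2\le|V_i|\le3q$ and $V_i$ meets at most $\gamma q^2$ funky pairs. Call a vertex \emph{fine} if it lies in a fine set and in at most $\gamma q$ funky pairs. All but $o(n)$ vertices are fine.

\begin{claim}\label{root}
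After rotating or reflecting the indices, there is an induced path $\tau=(x_1,x_2,x_3,x_4)$ of fine vertices $x_a\in V_a$ with
\[
D(\tau)\ge(1-o(1))\,\Pi/\pi\ge(1-o(1))\Lambda,
\]
where $\pi=|V_1||V_2||V_3||V_4|$, $\Lambda=\beta^{k-4}e^{\lambda|U|}$ and $U=V\setminus N(\{x_2,x_3\})$.
\end{claim}

\begin{proof}
By Lemma~\ref{count}, we have $\Prb(X_a=u)=O(1/(kq))$, and $\Prb(X_a=u,X_b=v)=O(1/(kq^2))$ for $a\ne b$. So whp $X_1,\dots,X_4$ are fine and span no funky pair. Since a path on four vertices is prime, they then lie in one set $V_i$ or in four consecutive sets. In the first case, $|N(X_1)\triangle N(X_4)|\le3q+2\gamma q$. But this symmetric difference contains $T_0\cup T_2\cup T_3\cup T_5$, which whp has at least $4q-o(q)$ vertices. So whp the second case occurs.

Now sum over all ordered induced paths $\tau$ of four fine vertices in consecutive sets, writing $\pi(\tau)$ for the product of the sizes of these sets. We have $\sum D(\tau)\ge(1-o(1))2k\Pi$ and $\sum1/\pi(\tau)\le2k$. So some $\tau$ satisfies the first inequality. As $x_2$ and $x_3$ are fine, $U$ contains only $o(q)$ vertices of $V_1\cup\dots\cup V_4$. Hence $\Lambda\le(1+o(1))\Pi/\prod_{a\le4}\phi(|V_a|)\le(1+o(1))\Pi/\pi$.
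\end{proof}

Run the walk from $(x_2,x_3,x_4)$ for $k-4$ steps, and call the chosen vertices $x_5,\dots,x_k$. A \emph{state} is a sequence $\rho=(x_1,\dots,x_j)$ with $4\le j\le k$ that can arise in this way. Let
\[
U(\rho)=V\setminus N(\{x_2,\dots,x_{j-1}\}),\qquad C(\rho)=N(x_j)\cap U(\rho),\qquad \Lambda(\rho)=\beta^{k-j}e^{\lambda|U(\rho)|}.
\]
So $C(\rho)$ is the current set of candidates. A \emph{completion} of $\rho$ is a sequence $(x_{j+1},\dots,x_k)$ that turns $\rho$ into a labelled cycle. Let $M(\rho)$ be the number of completions divided by $\Lambda(\rho)$. Every completion is an extension of $(x_2,\dots,x_j)$, so $M(\rho)\le1$ by (W2). For $j<k$ we have
\begin{equation}\label{mart}
M(\rho)=\frac1{\phi(|C(\rho)|)}\sum_{x\in C(\rho)}M(\rho x).
\end{equation}
Thus $M$ is a martingale along the walk, if we set $M=0$ once the walk has stopped.

By Claim~\ref{root}, there is a positive $\eta=o(1)$ with $M(\tau)\ge1-\eta^3$. Call a state $\rho$ \emph{good} if $M(\rho)\ge1-\eta$, and call a candidate $x\in C(\rho)$ \emph{good} if $\rho x$ is good. The walk \emph{fails} when it stops early or chooses a candidate that is not good. By optional stopping, this happens with probability at most $\eta^2$. Each candidate on offer is chosen with probability at least $1/\phi(\Delta)$. So the expected number of non-good candidates offered up to the first failure is at most $\eta^2\phi(\Delta)=O(\eta^2q)$.

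Call a run \emph{nice} if it does not fail and is offered at most $\eta q$ non-good candidates in total. A run is nice with probability $1-O(\eta)$. For a nice run and $5\le j\le k$, let $A_j$ be the set of good candidates for $x_j$. These are disjoint subsets of $U$. Let $A_0$ be the rest of $U$, and let $A_{>j}=A_{j+1}\cup\dots\cup A_k$. We write $S\approx S'$ if $|S\triangle S'|=O(\eta q)$.

\begin{claim}\label{layers}
For a nice run, $|A_0|=O(\eta q)$ and $|A_j|\ge q/3$ for $5\le j\le k$. A vertex of $A_j$ is adjacent to $x_1$ if and only if $j=k$. If $5\le j<k$ and $x\in A_j$, then $N(x)\cap A_{>j}\approx A_{j+1}$.
\end{claim}

\begin{proof}
The final state $\rho$ satisfies $e^{-\lambda|U(\rho)|}=M(\rho)\ge1-\eta$, and $A_0$ consists of $U(\rho)$ and the non-good candidates. This bounds $|A_0|$. By \eqref{mart}, a good state with $j<k$ has at least $(1-\eta)\beta$ candidates, which bounds $|A_j|$. The statement about $x_1$ holds because every good state has a completion.

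For the last statement, let $\rho=(x_1,\dots,x_{j-1})$. The good states $\rho x$ and $\rho x_j$ have the same set $U(\cdot)$, and hence the same value $\Lambda'$ of $\Lambda(\cdot)$. Read backwards, a completion of either state is an extension of $(x_{j-1},\dots,x_2,x_1)$ of length $k-j$. By (W2), there are at most $\Lambda'$ such extensions. So the two states have at least $(1-2\eta)\Lambda'$ common completions.

Each common completion begins in $C(\rho x)\cap C(\rho x_j)$. As $M\le1$, at most $\Lambda'/|C(\rho x)|$ of them begin with any given vertex, and likewise for $x_j$. So the intersection contains a $1-2\eta$ fraction of both sets, and $C(\rho x)\approx C(\rho x_j)$. Finally, $C(\rho x)\approx N(x)\cap A_{>j}$ and $C(\rho x_j)\approx A_{j+1}$.
\end{proof}

\begin{claim}\label{unique}
Let two nice runs give the sets $A_j$ and $A_j'$. Then $A_j\triangle A_j'\subseteq A_0\cup A_0'$ for $5\le j\le k$.
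\end{claim}

\begin{proof}
We have $A_5=A_5'$. Assume the statement for all indices up to some $j<k$. Then $A_{>j}$ and $A'_{>j}$ agree outside $A_0\cup A_0'$. If the statement fails for $j+1$, then by symmetry we may assume that there is a vertex $y\in A'_{j+1}\cap A_i$ with $i\ge j+2$. This vertex is not adjacent to $x_1$, so $i<k$.

Applying Claim~\ref{layers} to a vertex of $A_j\cap A_j'$ gives $A_{j+1}\approx A'_{j+1}$, and hence $A_{>j+1}\approx A'_{>j+1}$. Applying it to a vertex of $A_{j+1}\cap A'_{j+1}$ gives $A_{j+2}\approx A'_{j+2}$. Therefore
\[
N(y)\cap A_{>j+1}\approx N(y)\cap A'_{>j+1}\approx A'_{j+2}\approx A_{j+2}.
\]
But $y$ is adjacent to almost all of $A_{i+1}$, and $i+1>j+2$. This is a contradiction. The induction hypothesis is an exact inclusion, so the errors do not accumulate.
\end{proof}

Fix the sets $A_j$ of one nice run. By (W1), the walk visits $A_0$ with probability $O(\eta)$. So by Claim~\ref{unique}, whp the run is nice and $x_j\in A_j$ for all $j\ge5$. By \eqref{prob}, a nice run with final state $\rho$ has probability $1/(M(\rho)\Lambda)\le1/((1-\eta)\Lambda)$. Hence $A_5\times\dots\times A_k$ contains at least $(1-o(1))\Lambda$ completions of $\tau$. Note that $\Lambda\ge\prod_{j\ge5}|A_j|$ and $\Lambda\ge D(\tau)$.

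Let $A_a=V_a\setminus U$ for $1\le a\le4$, so that $|A_a|=(1-o(1))|V_a|$. By Claim~\ref{root}, $\prod_{j=1}^k|A_j|\ge(1-o(1))\pi D(\tau)\ge(1-o(1))\Pi$. Choose $y_j\in A_j$ uniformly and independently for $1\le j\le k$. Whp $(y_5,\dots,y_k)$ completes $\tau$.

Each vertex is chosen with probability $O(1/q)$, and $V_1,\dots,V_4$ and $x_1,\dots,x_4$ are fine. So whp no $y_j$ forms a funky pair with any of $x_1,\dots,x_4,y_1,\dots,y_4$, and no $y_j$ with $j\ge5$ lies in $V_1\cup\dots\cup V_4$. In that case $y_1y_2y_3y_4$ is an induced path, and for $a\le4$ the vertices $y_a$ and $x_a$ have the same neighbors among $y_5,\dots,y_k$. Thus whp $(y_1,\dots,y_k)$ is a labelled cycle.
\end{proof}

From now on, funky pairs are taken with respect to the sets $A_1,\dots,A_k$ of Lemma~\ref{partition}. If $t$ vertices lie outside these sets, then
\[
(1-o(1))\Pi\le\prod_j|A_j|\le\prod_j\phi(|A_j|)=\Pi e^{-\lambda t}.
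\]
So $t=o(q)$, and by \eqref{tight} we have $q-o(q)\le|A_j|\le q+1+o(q)$ uniformly in $j$. A uniformly random transversal $y\in A_1\times\dots\times A_k$ contains a funky pair with probability $\delta=o(1)$.

\begin{claim}\label{exceptional}
There is a set $Z$ of $o(q)$ vertices, containing all vertices outside the $A_j$, with the following properties. Every vertex outside $Z$ is in $o(q)$ funky pairs, and there are $o(q^2)$ funky pairs disjoint from $Z$.
\end{claim}

\begin{proof}
Let $h$ be the indicator of the event that $y$ contains a funky pair, and take a positive $\eta=o(1)$ with $\eta^3\ge\delta$. Besides the $t$ uncovered vertices, put into $Z$ each $v\in A_j$ with $\E(h\mid y_j=v)>\eta$. The functions $\E(h\mid y_j)-\delta$ are orthogonal projections of $h-\delta$ onto mutually orthogonal subspaces, so their variances add up to at most $\delta$. Hence $|Z|\le t+3q\delta/(\eta-\delta)^2=o(q)$.

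If $v\notin Z$ is in $f(v)$ funky pairs, then $1-\eta\le e^{-f(v)/(3q)}$, so $f(v)=o(q)$. Let $\xi$ count the funky pairs in $y$ that are disjoint from $Z$. Separating disjoint from intersecting pairs gives
\begin{equation}\label{second}
\E\,\xi(\xi-1)\le(\E\xi)^2+o(1)\,\E\xi.
\end{equation}
So $\delta\ge\Prb(\xi>0)\ge(\E\xi)^2/\E\xi^2\ge\E\xi/(2+\E\xi)$. Thus $\E\xi=o(1)$, as required.
\end{proof}

\begin{case}
$q$ is constant.
\end{case}

Here $Z$ is empty, there are no funky pairs, and every part has size $q$ or $q+1$. So $G$ is a balanced blow-up, contrary to our assumption.

\begin{case}
$q\to\infty$.
\end{case}

Remove $Z$ from the parts. Adding or removing $o(q)$ vertices in total keeps $|A_j|=(1+o(1))q$ and $\prod_j|A_j|=(1+o(1))\Pi$.

\begin{claim}\label{place}
Every $v\in Z$ can be placed in a part so that it forms $o(q)$ funky pairs with vertices outside $Z$.
\end{claim}

\begin{proof}
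By Lemma~\ref{count}, $v$ is in at least $(1-o(1))\Pi/q$ cycles. By the same lemma, only $o(\Pi/q)$ of them contain a second vertex of $Z$ or a funky pair disjoint from $Z$. In each of the others, the remaining path is prime, so it lies in one part or meets $k-1$ parts. The first kind accounts for at most $k(2q)^{k-1}/(k-1)!=o(\Pi/q)$ cycles.

For a random transversal $y$, let $S=\{j:vy_j\in E\}$. Call $S$ \emph{valid with center $i$} if $S\setminus\{i\}=\{i-1,i+1\}$, and let $p_i$ be the probability of this event. There are at most $p_i\prod_{j\ne i}|A_j|=(1+o(1))p_i\Pi/q$ cycles of the second kind that miss $A_i$. Hence $\sum_ip_i=1-o(1)$.

Let $S'$ be an independent copy of $S$. Form $S''$ by copying each coordinate from $S$ or from $S'$ according to a fair coin. Then $S''$ has the same distribution as $S$. Two valid sets that differ in one element have the same center. So if $S$ and $S'$ are valid with different centers, then some set between $S\cap S'$ and $S\cup S'$ is invalid, and $S''$ equals that set with probability at least $2^{-6}$. It follows that whp $S$ and $S'$ are valid with the same center.

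Thus $p_i=1-o(1)$ for some $i$. If placing $v$ in $A_i$ creates $f(v)$ funky pairs, then $p_i\le e^{-f(v)/(3q)}$. So $f(v)=o(q)$.
\end{proof}

Place all vertices of $Z$ in this way. Now the parts cover $V$, every vertex is in $o(q)$ funky pairs, and the total number of funky pairs is $f=o(q^2)$.

\begin{claim}\label{nofunky}
There are no funky pairs.
\end{claim}

\begin{proof}
Suppose that $f>0$, and flip all funky pairs to obtain a blow-up $G_1$. Every transversal containing a funky pair induces $C_k$ in $G_1$. Inequality \eqref{second} holds for the number $\xi$ of funky pairs in a random transversal, so $\Prb(\xi>0)\ge\E\xi-\E\binom\xi2=(1-o(1))\E\xi$. Hence there are at least $(1-o(1))f\Pi/q^2$ such transversals.

No cycle of $G$ contains exactly one funky pair. Otherwise its vertices would induce in $G_1$ a path or a cycle with one chord. This graph is prime and meets two parts, so it would be a transversal. But transversals induce $C_k$ in $G_1$. By Lemma~\ref{count}, the number of cycles of $G$ with at least two funky pairs is at most
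\[
f\cdot o(q)\cdot O(\Pi/q^3)+f^2\cdot O(\Pi/q^4)=o(f\Pi/q^2).
\]
Sets without a funky pair are not affected by the flips. So $G_1$ has more induced $k$-cycles than $G$, a contradiction.
\end{proof}

\begin{claim}\label{balance}
The blow-up $G$ is balanced.
\end{claim}

\begin{proof}
We adapt the final step of~\cite{LMP}. We have $I(n)=\prod_j|A_j|+\sum_jI(|A_j|)$. Suppose that two parts have sizes $a\ge b+2$. Replace them by extremal graphs on $a-1$ and $b+1$ vertices. The product grows by
\[
\frac{a-b-1}{ab}\prod_j|A_j|\ge\frac{(a-b)q^{k-2}}3 .
\]
Deleting a vertex that lies in the fewest copies shows that $I(a)-I(a-1)\le kI(a)/a$. Duplicating a vertex that lies in the most copies shows that $I(b+1)-I(b)\ge kI(b)/b$. Also $kI(t)/t=c(t)\binom{t-1}{k-1}$, where $c(t)=I(t)/\binom tk$ for $t\ge k$ and $c(t)=1$ otherwise. The function $c$ is non-increasing, so the sum drops by at most
\[
\binom{a-1}{k-1}-\binom{b-1}{k-1}\le(a-b)\frac{(2q)^{k-2}}{(k-2)!}=o\bigl((a-b)q^{k-2}\bigr).
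\]
This contradicts the extremality of $G$.
\end{proof}

So $G$ is a balanced blow-up in both cases, and Theorem~\ref{main} follows.

\section{Proof of Lemma~\ref{key}}\label{sec:key}

We use the chain rule for entropy and relative entropy, and three standard inequalities. If a distribution $P$ has relative entropy $\kappa$ with respect to $Q$, then every event $\mathcal A$ satisfies
\begin{equation}\label{standard}
|P(\mathcal A)-Q(\mathcal A)|\le\sqrt\kappa,\qquad
\bigl(\sqrt{P(\mathcal A)}-\sqrt{Q(\mathcal A)}\bigr)^2\le\kappa,\qquad
P(\mathcal A)\log\frac1{Q(\mathcal A)}\le\kappa+\log2 .
\end{equation}

Let $\sigma_j=(X_{j+1},\dots,X_k)$, a path ending in $X_k=X_0$. The set $F(\sigma_j)$ consists of the neighbors of $X_0$ all of whose neighbors on $X$ lie among $X_0,\dots,X_j$. It grows with $j$, and it contains $T_1$ for $2\le j\le k-1$. Put
\begin{align*}
\eps_j&=\E\log\phi(|F(\sigma_j)|)-H(X_1\mid\sigma_j)&&(2\le j\le k-1),\\
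g_j&=\E|F(\sigma_j)\setminus F(\sigma_{j-1})|/q&&(3\le j\le k-1).
\end{align*}
Then $\sum_jg_j\le\Delta/q=O(1)$. The number $\eps_j\ge0$ is the expected relative entropy of $X_1$, given $\sigma_j$, with respect to the first step of the walk from $\sigma_j$. By rotation and the chain rule, for $s<j$ the relative entropy of $(\sigma_j,X_1,\dots,X_s)$ with respect to $\sigma_j$ followed by $s$ steps of the walk equals
\begin{equation}\label{block}
\eps_j+\eps_{j-1}+\dots+\eps_{j-s+1}.
\end{equation}

In this section, let $U=V\setminus N(X)$. Reveal $X_1,\dots,X_k$ in order. The sets $F(X_1,\dots,X_\ell)$ are disjoint and avoid $U$, and the last vertex has at most $\Delta$ options. Hence
\[
\log(2k\Pi)\le H(X)\le\log n+(k-2)\log\beta+\lambda(n-\E|U|)-\sum_j\eps_j+\log\Delta .
\]
Since $n\Delta/(2k\beta^2)=O(1)$, we get
\begin{equation}\label{budget}
\sum_j\eps_j=O(1)\qquad\text{and}\qquad\E|U|=O(q).
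\end{equation}

Pass to a subsequence along which $\eps_j+g_j$ converges for each fixed $j\ge3$. The limits have a finite sum. So if $L\le\sqrt k$ tends to infinity slowly enough, then
\begin{equation}\label{scale}
\sum_{J\le j\le L}(\eps_j+g_j)=o(1)\qquad\text{whenever }J\to\infty.
\end{equation}
Any smaller $L\to\infty$ has the same property. We write $\sigma=\sigma_L$.

Let $J\to\infty$ with $J\le L$. By \eqref{standard}, \eqref{block} and \eqref{scale}, we have the following.
\begin{itemize}
\item[(T1)] For $s\le J/2$, the distribution of $(\sigma_J,X_1,\dots,X_s)$ is within total variation distance $o(1)$ of that of $\sigma_J$ followed by $s$ steps of the walk.
\item[(T2)] Let $s$ be fixed and let $f$ take values in $[0,1]$. Then $\E f(\sigma_J,X_1,\dots,X_s)=o(1)$ if and only if $\E\sum_yf(\sigma_J,y)=o(q^s)$, where $y$ runs over the extensions of $\sigma_J$ of length $s$.
\end{itemize}
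Here (T2) follows from (T1) and (W3). Our first claim says that short extensions stay close to the cycle.

\begin{claim}\label{local}
Fix $s\ge1$, and let $J\to\infty$ with $J\le L$. The expected number of extensions $(y_1,\dots,y_s)$ of $\sigma$ with $y_s\notin N(\{X_0,\dots,X_J\})$ is $o(q^s)$.
\end{claim}

\begin{proof}
First consider extensions of $\sigma$ that are not extensions of $\sigma_J$. For some $0\le i<s$, the sequence $(y_1,\dots,y_i)$ extends $\sigma_J$ and
\[
y_{i+1}\in F(\sigma y_1\dots y_i)\setminus F(\sigma_Jy_1\dots y_i).
\]
For $(y_1,\dots,y_i)=(X_1,\dots,X_i)$, the set on the right has expected size $q\sum_{J-i<j\le L-i}g_j=o(q)$. By (T2), the expected number of these extensions is $o(q^s)$.

Now consider an extension of $\sigma_J$ with $y_s\notin N(\{X_0,\dots,X_J\})$. Then $y_s\in U$. There are at most $|U|\Delta^{s-1}$ sequences of $s$ successively adjacent vertices that end in $U$. Each of them plays this role for at most one rotation of $X$, since $y_1$ is adjacent to $X_0$ and has all its neighbors on $X$ among $X_0,\dots,X_J$. By \eqref{budget}, the expected number is $O(q^s/k)$.
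\end{proof}

Next we rule out short cuts. The idea is that a short cut shifts the distribution of the final length of the walk, while this distribution has a large atom.

\begin{claim}\label{short}
For every fixed $j\ge3$, we have $g_j=o(1)$.
\end{claim}

\begin{proof}
For a sequence $\rho$, let $\mu_\rho(t)$ be the probability that the walk from $\rho$ stops when the whole sequence has exactly $t$ vertices. We first establish three properties of these distributions.

\emph{(a) The distribution $\mu_\sigma$ hardly changes during the first steps.} Along the walk from $\sigma$, the vectors $\mu$ form a martingale in $\ell^2(\mathbb Z)$ of norm at most one. (After the walk has stopped, we take the point mass at its length.) So the expected squared norms of the increments add up to at most one. Let $R=\lfloor\sqrt L\rfloor$. There is an $i\le L/3$ such that the steps $i+1,\dots,i+R$ contribute $o(1)$ to this sum. By (T1), the sequence after $i$ steps is distributed like $\sigma_{L-i}$, up to total variation $o(1)$. The claim does not involve $L$, so we may replace $L$ by $L-i$, keeping $R$. Then, for any $s\le R$, whp the first $s$ steps $y$ of the walk satisfy $\|\mu_{\sigma y}-\mu_\sigma\|_\infty=o(1)$.

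\emph{(b) For every $\gamma>0$ there is a $c>0$ with $\Prb(\|\mu_\sigma\|_\infty\ge c)\ge1-\gamma$.} By \eqref{block}, \eqref{budget} and Markov's inequality, there is a $K=K(\gamma)$ such that with probability at least $1-\gamma$ the path $\sigma$ has the following two properties. Given $\sigma$, the relative entropy of $(X_1,\dots,X_{L-1})$ with respect to the walk is at most $K$, and $\E(|U|\mid\sigma)\le Kq$.

Fix such a $\sigma$. Let $\mathcal A$ be the set of its extensions $y$ of length $L-1$ with $|V\setminus N^-(\sigma y)|\le2\Delta+2Kq$. Then $(X_1,\dots,X_{L-1})\in\mathcal A$ with probability at least $1/2$. By \eqref{standard}, the walk begins with an element of $\mathcal A$ with probability at least $e^{-2K}/4$. By (W1), the expected number of further steps is then at most $(2\Delta+2Kq)/\beta=O_K(1)$. This gives the required atom.

\emph{(c) If $\rho$ and $\rho'$ have the same last vertex and $b=|N^-(\rho)\triangle N^-(\rho')|$, then the two walks can be coupled to make the same steps, except with probability $O(b/q)$.} Indeed, two steps with candidate sets $F$ and $F'$ are at total variation distance $O(|F\triangle F'|/q)$. While the walks agree, the successive sets $F\triangle F'$ are disjoint subsets of $N^-(\rho)\triangle N^-(\rho')$.

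Now suppose that $g_j$ does not tend to zero. After passing to a subsequence, it is bounded away from zero. Consider the triples $(\sigma,y,v)$ in which $y=(y_1,\dots,y_R)$ extends $\sigma$, the vertex $v$ lies in $F(\sigma)$, and the last neighbor of $v$ in $y$ is $y_j$. Give such a triple the mass $\Prb(\sigma)p_\sigma(y)/q$. By (T1), the total mass is at least $g_j-o(1)$.

The short cut $y^*=(v,y_j,\dots,y_R)$ is also an extension of $\sigma$. Since $N^-(\sigma y^*)\subseteq N^-(\sigma y)\cup N(v)$, formula \eqref{prob} gives $p_\sigma(y)\le e^{\lambda\Delta}\beta^{2-j}p_\sigma(y^*)$. So the mass of a triple is
\begin{equation}\label{mass}
O(q^{1-j})\,\Prb(\sigma)\,p_\sigma(y^*).
\end{equation}
A triple is determined by $(\sigma,y)$ and $v$, and also by $(\sigma,y^*)$ and $(y_1,\dots,y_{j-1})$. Hence the mass of any event concerning $(\sigma,y)$ alone, or $(\sigma,y^*)$ alone, is at most a constant times its probability under the walk. By (a), outside a set of mass $o(1)$, both $\mu_{\sigma y}$ and $\mu_{\sigma y^*}$ are within $o(1)$ of $\mu_\sigma$.

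We next compare $N^-(\sigma y)$ and $N^-(\sigma y^*)$. A vertex $u\in N^-(\sigma y^*)\setminus N^-(\sigma y)$ gives an extension $(v,u)$ of $\sigma$ in which $u$ has no neighbor among $X_0$ and the first $R-j$ vertices of $y$. A vertex $u\in N^-(\sigma y)\setminus N^-(\sigma y^*)$ gives an extension $(y_1,\dots,y_i,u)$ with $i<j$ in which $u$ has no neighbor among $X_0$ and the first $R-j$ vertices of $y^*$. By (T1), Claim~\ref{local} with $J=R-j$ remains true when $X_1,\dots,X_J$ are replaced by steps of the walk. Using \eqref{mass} for the second kind of vertex, we find that the integral of $|N^-(\sigma y)\triangle N^-(\sigma y^*)|$ with respect to our masses is at most
\[
q^{-1}o(q^2)+\sum_{1\le i<j}O(q^{1-j})\,\Delta^{j-1-i}\,o(q^{i+1})=o(q).
\]
By (c), outside a set of mass $o(1)$ we have $\mu_{\sigma y}(t)=\mu_{\sigma y^*}(t-j+2)+o(1)$ uniformly in $t$.

Therefore, with probability bounded away from zero, $\mu_\sigma(t)=\mu_\sigma(t-j+2)+o(1)$ uniformly in $t$. As $j\ge3$ and $\sum_t\mu_\sigma(t)=1$, this forces $\|\mu_\sigma\|_\infty=o(1)$. This contradicts (b).
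\end{proof}

Together with \eqref{scale}, Claim~\ref{short} gives
\begin{equation}\label{nochord}
\sum_{3\le j\le L}g_j=o(1).
\end{equation}

\begin{claim}\label{complete}
The expected number of triples $(v,x,y)$ with $v,x\in F(\sigma)$ and $y\in F(\sigma x)\setminus N(v)$ is $o(q^3)$.
\end{claim}

\begin{proof}
By (T2), it suffices to show that the expected number of extensions $(x,y)$ of $\sigma$ with $y\notin N(X_1)$ is $o(q^2)$.

Fix $i\ge2$, and consider those for which the first neighbor of $y$ among $X_1,X_2,\dots$ is $X_i$. Then $(X_1,\dots,X_i,y)$ extends $\sigma$, and $x\in F(\sigma)\cap N(y)$. By \eqref{nochord}, we have $\E|F(\sigma)\cap N(X_{i+1})|=o(q)$. So by (T2), the expected number of pairs consisting of an extension $(y_1,\dots,y_i,y)$ and a vertex $x\in F(\sigma)\cap N(y)$ is $o(q^{i+2})$. Apply (T2) in the other direction, to the first $i$ vertices. It shows that the expected number of such pairs with $(y_1,\dots,y_i)=(X_1,\dots,X_i)$ is $o(q^2)$.

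This holds for each fixed $i$, and hence for the sum over $2\le i\le J$ if $J\to\infty$ slowly enough. Claim~\ref{local} covers the remaining extensions.
\end{proof}

By Claim~\ref{complete} and (T2), applied to $(x,y)=(X_1,X_2)$, we have $\E|F(\sigma)\setminus N(X_2)|=o(q)$. By \eqref{nochord}, we have $\E|F(\sigma)\setminus F(\sigma_2)|=o(q)$. Since $F(\sigma_2)\cap N(X_2)=T_1$, it follows that
\begin{equation}\label{twins}
\E|F(\sigma)\setminus T_1|=o(q).
\end{equation}
Further, $\E\log\bigl(\phi(|F(\sigma)|)/|F(\sigma)|\bigr)\le\eps_L=o(1)$. So \eqref{tight} and \eqref{twins} give the first statement of Lemma~\ref{key}. For the second statement, we again distinguish two cases.

\setcounter{case}{0}
\begin{case}
$q\to\infty$.
\end{case}

Here $\E\sum_i|T_i|=k\,\E|T_1|\ge(1-o(1))kq=(1-o(1))n$, and we are done.

\begin{case}
$q$ is constant.
\end{case}

We may assume that $\Delta$ is constant as well. The first statement is no longer enough, since $kq$ can be much smaller than $n$. It remains to exclude vertices with neighbors far apart on $X$.

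For $3\le j\le k-4$, call $X$ \emph{$j$-clean} if $F(\sigma_j)=T_1$ and $F(\sigma_jz)=T_2$ for every $z\in T_1$. If $j\ge4$, then $j$-clean implies $(j-1)$-clean. Let $s_i$ be the largest $j$ for which the rotated cycle $(X_{i+1},\dots,X_{i+k})$ is $j$-clean, with $s_i=0$ if there is no such $j$.

By \eqref{twins}, whp $F(\sigma)=T_1$ and, after a rotation, $F(\sigma X_1)=T_2$. By Claim~\ref{complete}, whp $F(\sigma z)$ is the same set for all $z\in F(\sigma)$. So $s_0\ge L$ whp.

Suppose that $3\le s_0<k-4$. Then one of the candidate sets in the definition grows when $j$ passes from $s_0$ to $s_0+1$, and the new candidate is adjacent to $X_{s_0+1}$. Hence, with distances measured in $G$,
\begin{equation}\label{link}
\dist(X_i,X_{i+s_i+1})\le3\qquad\text{whenever }3\le s_i<k-4 .
\end{equation}
Let $r=\Delta+3$ and $m_i=\min\{s_{i+1},\dots,s_{i+r}\}$.

\begin{claim}\label{slow}
$\E|m_1-m_0|=O(1)$.
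\end{claim}

\begin{proof}
We have $\E(m_0-m_{-1})=0$ and $m_{-1}\ge\min\{s_0,m_0\}$. So it suffices to show that the expected number of integers $j$ with $s_0<j\le m_0$ is $O(1)$. Let $d=r\Delta+4$. We discard the $O(1)$ values of $j$ with $\dist(X_0,X_{j+1})\le d+2$. In particular, $j\ge d+2$.

Call an extension of $\sigma_j$ \emph{doomed} if it is not an initial segment of any labelled cycle $X'$ that ends with $\sigma_j$ and for which $N(X')$ contains all vertices within distance $d$ of $X_0$. We show that if $s_0<j\le m_0$, then $\sigma_j$ has a doomed extension of length at most $d$. Suppose not. Then in particular every extension of length at most $d$ can be prolonged.

Let $G'=G-N(\sigma_j)$. For $1\le i\le r$, the $i$-th rotation of $X$ is $(j-i)$-clean. That is,
\[
F(\sigma_jX_1\dots X_i)=T_{i+1}\qquad\text{and}\qquad F(\sigma_jX_1\dots X_iz)=T_{i+2}\quad\text{for }z\in T_{i+1}.
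\]
So for $2\le a\le r+1$, the class $T_a$ is completely joined to $T_{a+1}$, and all its neighbors in $G'$ lie in $T_2\cup\dots\cup T_{a+1}$. Thus $Z=T_2\cup\dots\cup T_{r+1}$ induces a blow-up of a path, and the only edges of $G'$ leaving $Z$ go from $T_{r+1}$ to $T_{r+2}$.

Let $v\in F(\sigma_j)$, and let $A=F(\sigma_jv)$ be its non-empty neighborhood in $G'$. Suppose first that some $y\in A$ is outside $Z$. Take a cycle $X'$ showing that $(v,y)$ is not doomed. Then $X_2'\dots X'_{j-1}$ is an induced path in $G'$ with both ends outside $Z$, because $X'_{j-1}$ is far from $X_0$. If this path met $T_2\cup\dots\cup T_r$, it would contain two disjoint edges between $T_{r+1}$ and $T_{r+2}$, and these span a $4$-cycle. So the vertices $X_2,\dots,X_{r-1}$ have no neighbor on this path. They have no neighbor in $\sigma_j$, and they are far from $X'_j$. Hence all $\Delta+1$ of them are adjacent to $v$, which is impossible. Therefore $A\subseteq Z$.

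Let $a$ be maximal such that $A$ contains a vertex $y\in T_a$. Suppose that there is a vertex $y'\in T_a\setminus A$. Then one of $(v,y,y')$ and $(v,y,X_{a+1},y')$ is an extension, and all its prolongations stay in $T_a$. Suppose instead that $T_a\subseteq A$ and $a\ge3$. Then one of $(v,X_{a-1})$ and $(v,X_a,X_{a-1})$ is an extension, and all its prolongations stay in $T_2\cup\dots\cup T_{a-1}$. Either way, we reach an extension of length at most $d$ that cannot be prolonged.

Hence $A=T_2$. As $v$ is far from $X_j$, it follows that $v\in T_1$. Since $v$ was arbitrary, $X$ is $j$-clean, contradicting $j>s_0$. So a doomed extension exists.

Let $p_j$ be the probability that $(X_1,\dots,X_d)$ begins with a doomed extension of $\sigma_j$. Let $p_j'$ be the same probability for the walk from $\sigma_j$. The first event requires a vertex of $U$ within distance $d$ of $X_0$. So $p_j=O(1/k)$, by rotation and \eqref{budget}. By \eqref{standard} and \eqref{block},
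\[
p_j'\le2p_j+2(\eps_j+\dots+\eps_{j-d+1}).
\]
By (W3), the probability that $j$ is not discarded and $s_0<j\le m_0$ is $O(p'_j)$. Summing over $j$ and using \eqref{budget} proves the claim.
\end{proof}

By Claim~\ref{slow}, a short path between distant parts of $X$ typically comes with many parallel ones. We now show that this creates too many induced paths that return close to their start.

\begin{claim}\label{long}
Whp $s_0>k-L$.
\end{claim}

\begin{proof}
Suppose that $\Prb(s_0\le k-L)\ge3c$ along a subsequence, for a constant $c>0$. Since $s_i\ge L$ whp, we have $\Prb(L\le m_0\le k-L)\ge2c$. By Claim~\ref{slow} and Markov's inequality, there is a constant $K$ such that for every $i\ge1$,
\begin{equation}\label{drift}
\Prb\bigl(L\le m_0\le k-L\text{ and }|m_i-m_0|\le Ki\bigr)\ge c .
\end{equation}
Call a pair of integers $(a,a')$ with $1\le a\le k$ \emph{parallel} if
\[
0<a'-a\le2\sqrt L,\qquad L/2\le s_a,s_{a'}\le k-L/2,\qquad|s_a-s_{a'}|\le2K(a'-a).
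\]
Let $\Sigma$ be the sum of $1/(a'-a)$ over all parallel pairs.

If $i\le\sqrt L$ is a positive multiple of $2r$, then the event in \eqref{drift} gives a parallel pair with $1\le a\le r$ and $i<a'\le i+r$. These pairs are distinct for different $i$. Summing over $i$ and using rotation, we obtain $\E\Sigma=\Omega(k\log L)$.

We now bound $\E\Sigma$ from above. For a parallel pair, let $b=a+s_a+1$ and $b'=a'+s_{a'}+1$. Let $\alpha$ be the short arc of $X$ between $X_a$ and $X_{a'}$, and let $\alpha'$ be the short arc between $X_b$ and $X_{b'}$. Both have $O(a'-a)=O(\sqrt L)$ vertices, so they are disjoint and have no edges between them. By \eqref{link}, there is a path $Q$ of length at most three from $X_a$ to $X_b$.

Let $P$ be a shortest path from $X_{a'}$ to $X_{b'}$ in $G[\alpha\cup\alpha'\cup Q]$. Then $P$ is an induced path with $|P|=O(a'-a)$ vertices, and by \eqref{link} its ends are at distance at most three in $G$. The set $B=P\setminus(\alpha\cup\alpha')$ consists of one vertex or two consecutive vertices of $P$, and it is within distance two of $X_a$.

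Given $P$, there are at most $2|P|$ options for $B$. The set $P\setminus B$ has two components and lies on $X$. By Lemma~\ref{count}, there are $O(\Pi w(P))$ options for the cycle, each with $2k$ labellings. Then there are $O(1)$ options for $a$, and $a'$ is determined by the first vertex of $P$. Since $1/(a'-a)=O(1/|P|)$ and $I(n)\ge\Pi$, we get
\[
\E\Sigma=O\Bigl(\sum_Pw(P)\Bigr),
\]
where $P$ runs over the induced paths whose ends are at distance between one and three in $G$.

By \eqref{prob}, $\beta w(P)$ is at most the probability that the walk from the first vertex of $P$ begins by following $P$. By (W1), the walk from a vertex $x$ visits only $O(1)$ vertices within distance three of $x$, each at most once. So $\sum_Pw(P)=O(n)=O(k)$. This contradicts the lower bound on $\E\Sigma$, since $L\to\infty$.
\end{proof}

Finally, let $v\in N(X)$. It has at most $\Delta$ neighbors on $X$, and $\Delta L<k$. So it has a neighbor $X_i$ that is preceded on $X$ by $L-1$ non-neighbors of $v$. Thus $v\in F(X_{i-L+1},\dots,X_i)$, and this set equals $T_{i+1}$ if $s_i\ge k-L$. By Claim~\ref{long} and \eqref{budget}, the expected number of vertices outside the twin classes is at most
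\[
\E|U|+\Delta k\,\Prb(s_0<k-L)=o(n).
\]
This completes the proof of Lemma~\ref{key}.

\section{Further Directions}

Lidick\'y, Mattes, and Pfender~\cite{LMP} proved that the directed cycle $\vec C_5$ is a fractalizer, and conjectured the same for $\vec C_k$ for all $k\ge4$. Passing to underlying graphs, as they do for $k=5$, we obtain this conjecture for large $k$.

\begin{thm}
For $k\ge k_0$, the directed cycle $\vec C_k$ is a fractalizer among oriented graphs.
\end{thm}

\begin{proof}
The iterated balanced blow-up of $\vec C_k$ on $n\ge k$ vertices has $I(n)$ induced copies of $\vec C_k$. So the underlying graph of an extremal oriented graph is extremal for $C_k$, and all its induced $k$-cycles are cyclically oriented. By Theorem~\ref{main}, the underlying graph is a balanced blow-up. Two transversals that differ in one vertex share an edge, so they are oriented in the same direction. Hence all transversals are, and we have a balanced blow-up of $\vec C_k$. Now apply induction inside the parts.
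\end{proof}

The main remaining problem is the conjecture of Pippenger and Golumbic for $7\le k<k_0$. Our proof needs a long cycle in order to find, through \eqref{scale}, a stretch on which the greedy walk is almost exact. Small $k$ seems to require a different idea.

For the fractalizer property, Proposition~\ref{eleven} shows that $k_0\ge12$. We do not know whether $k_0=12$ works, or whether $C_9$ and $C_{10}$ are fractalizers. Ladders appear to be the closest competitors. Counting as in Proposition~\ref{eleven}, the prisms over $C_5$ and $C_6$ have $10$ induced $7$-cycles and $18$ induced $8$-cycles, against $8$ and $16$ in the balanced blow-ups of the same orders.

\end{document}
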